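\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\renewcommand{\k}{{\mathbb K}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ann}{\operatorname{ann}}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\proof}{\noindent{\it Proof:\ }}
\newcommand{\qed}{\hfill\rule{1.5mm}{1.5mm}\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\begin{document}

\title{Unique factorisation for quantisations of affine space}
\author{Claude}
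\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show how to deform a reflexive two-sided ideal along a flat family of graded algebras. This gives a noncommutative Auslander--Buchsbaum theorem: an Auslander-regular, Cohen--Macaulay graded algebra is factorial whenever it lies in a flat family that contains a polynomial ring, or an iterated Ore extension of a field. The dimension, the field and the parameter are arbitrary. We also show that factoriality lifts along filtrations. Sklyanin algebras, quantum groups at roots of unity, Iwasawa algebras of $p$-valued groups, and the enveloping algebras of all finite dimensional Lie algebras in any characteristic are therefore factorial.
\end{abstract}

\section*{Introduction}

In this paper, noetherian means left and right noetherian, modules are left modules unless we say otherwise, and $M^*=\Hom_A(M,A)$. The {\bf grade} $j(M)$ of a finitely generated module is the least $i$ with $\Ext^i_A(M,A)\neq0$, and $j(0)=\infty$. A connected graded algebra over a field $\k$ need not be generated in degree one. We call such an algebra $A$ {\bf regular} if it is noetherian, has finite global dimension, and satisfies the Auslander and Cohen--Macaulay conditions. These require, for each nonzero finitely generated left or right module $M$, that
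\[
j(N)\ge i \ \mbox{ for all submodules } N\subseteq\Ext^i_A(M,A),\qquad j(M)+\GK M=\GK A.
\]

A noetherian domain $A$ is {\bf factorial} if each nonzero two-sided ideal that is reflexive as a left or right module has the form $aA=Aa$. For commutative rings this is the usual notion. In general, it says that $A$ is a maximal order with trivial class group. A factorial ring that satisfies a polynomial identity is a unique factorisation ring in the sense of Chatters and Jordan \cite{CJ}. These facts, and the others that we quote, are stated in an Appendix.

A {\bf flat family} over a commutative ring $R$ is an $R$-algebra $\cA=\bigoplus_{n\ge0}\cA_n$ with $\cA_0=R$ and with each $\cA_n$ finitely generated and projective over $R$. We write $\cA_L=\cA\otimes_RL$. The {\bf fibres} of $\cA$ are the algebras $\cA/{\mathfrak p}\cA$, for ${\mathfrak p}$ a maximal ideal of $R$. A connected graded algebra $S$ is a {\bf normal extension} of $S'$ if $S'\cong S/xS$, where $x$ is a homogeneous normal nonzerodivisor of positive degree. We call $S$ {\bf elementary} if it is obtained from the base field by finitely many normal extensions and graded Ore extensions, with variables of positive degree. Polynomial rings, skew polynomial rings and quantum matrices are elementary.

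\medskip

A commutative regular local ring is normal and, by the theorem of Auslander and Buchsbaum \cite{AB}, factorial. The first property is well understood for quantum algebras. Stafford \cite{St} proved that regular algebras are maximal orders. Lenagan and Rigal proved the same for quantum determinantal rings, first for transcendental $q$ \cite{LR1} and then for all $q$ \cite{LR2}.

Much less is known about the second property. Launois, Lenagan and Rigal \cite{LLR} proved unique factorisation for quantum matrices and related algebras when $q$ is not a root of unity, and class groups of Ore extensions can be studied one variable at a time \cite{Ch}. Enveloping algebras are factorial in characteristic zero \cite{Mo}. Braun and Hajarnavis \cite{BH} took up the question for algebras with a polynomial identity. In characteristic $p$ there are positive answers for nilpotent Lie algebras \cite{Br} and, under hypotheses on the group and on $p$, for the centre of the enveloping algebra of a reductive Lie algebra \cite{PT,Ta}. These proofs depend on the particular algebra. The commutative proofs show that all reflexive modules of rank one are free, and this already fails for the homogenised Weyl algebra \cite{LB}.

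\medskip

Our main result, Theorem \ref{main}, is that {\it if one fibre of a flat family over a Dedekind domain is elementary, then every regular fibre is factorial}. In particular, the conclusion holds at special values of the parameter, such as roots of unity or torsion points of an elliptic curve, where the algebra acquires a large centre and many new reflexive ideals. In Theorem \ref{filtered} we prove that {\it a ring with a Zariskian filtration is factorial if its associated graded ring is regular and factorial}. The corresponding statement for maximal orders is in \cite{VV}. One consequence is that the centre of $U(\g)$ is a unique factorisation domain for every finite dimensional perfect Lie algebra $\g$ over every field.

A reflexive ideal of a special fibre need not deform as a two-sided ideal. We show that it deforms as a one-sided module, after a change in codimension four, and that its second Chern number vanishes. We then carry the deformed module to the elementary fibre, where a reflexive rank one module with vanishing second Chern number is free. Several of the tools are borrowed. The Chern number was used for noncommutative planes in \cite{LB,DV}. The depth argument in Proposition \ref{selfext} is familiar for orders over commutative rings, see \cite{IR}. The lifting and algebraisation steps are modelled on Grothendieck's local Lefschetz theory \cite{SGA}, the choice of lattice on \cite{La}, and the obstruction argument on \cite{Lo}.

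We conjecture that every regular algebra is factorial, but we have not been able to remove the hypothesis on the family. The missing ingredient is condition (G) of Section \ref{reduction}.

\section{Two invariants of a rank one module}\label{numerical}

In this section, $A$ is a regular algebra. It is a domain and a maximal order, by Fact \ref{orders}. For a finitely generated graded module $M$, with Hilbert series $H_M(t)$, set
\[
u_M(t)=H_M(t)/H_A(t).
\]
A finite free resolution shows that $u_M\in{\mathbb Z}[t^{\pm1}]$ and that $u_M(1)$ is the rank of $M$. If $M\neq0$, then $u_M$ is positive on the interval $(0,1)$. So Fact \ref{hilbert} and the Cohen--Macaulay condition give
\begin{equation}\label{order}
u_M(t)=(1-t)^{j(M)}w(t),\qquad w\in{\mathbb Z}[t^{\pm1}],\quad w(1)>0.
\end{equation}
Hence, for finitely generated graded modules $M$ and $N$, each on either side,
\begin{equation}\label{compare}
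\dim M_n\le\dim N_n\ \mbox{ for all }n\quad\Longrightarrow\quad j(M)\ge j(N).
\end{equation}

By a {\bf rank one module} we mean a finitely generated, graded, torsionfree module $F$ of rank one. We define integers $e(F)$ and $\Delta(F)$ by
\begin{equation}\label{delta}
u_F(t)\equiv t^{e(F)}\bigl(1-\Delta(F)(1-t)^2\bigr)\pmod{(1-t)^3}.
\end{equation}
The definition makes sense over any connected graded noetherian domain of finite global dimension. The free module $A(-e)$ has invariants $e$ and $0$. The integer $\Delta(F)$ plays the part of a second Chern number.

\begin{lemma}\label{hull}
Let $F$ be a rank one module.

(i) If $F'\supseteq F$ is a rank one module and $j(F'/F)\ge2$, then $e(F)=e(F')$ and $\Delta(F)\ge\Delta(F')$, with equality if and only if $j(F'/F)\ge3$. This applies to $F'=F^{**}$.

(ii) If $\Delta(F)=0$, then any nonzero map $F\to A(-e(F))$ of degree zero is injective, and its cokernel has grade at least $3$.
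\end{lemma}

\proof A nonzero map between rank one modules is injective. The module $F^{**}/F$ is isomorphic to $\Ext^2_A(N,A)$, where $N$ is a transpose of $F$, so it has grade at least $2$. The rest follows from (\ref{order}), (\ref{delta}) and the additivity of $u$. \qed

When $J$ is a two-sided ideal, we regard $\Ext^i_A(N,J)$ as a right module by means of the right action on $J$. It is finitely generated whenever $N$ is.

\begin{lemma}\label{grade}
Let $J$ be a nonzero graded ideal of $A$.

(i) For each finitely generated graded module $N$, we have $j(\Ext^i_A(N,J))\ge i$.

(ii) If $j(\Ext^1_A(J,J))\ge3$, then $\Delta(J)=0$.
\end{lemma}

\proof (i) A finite free resolution of $N$ gives a spectral sequence
\[
\Tor^A_p(\Ext^q_A(N,A),J)\ \Longrightarrow\ \Ext^{q-p}_A(N,J).
\]
The terms that contribute to $\Ext^i_A(N,J)$ have $q\ge i$. Compute them from a finite free resolution of the left module $J$. As a graded vector space, each is then a subfactor of a finite sum of shifts of $\Ext^q_A(N,A)$, a module of grade at least $q$. Now apply (\ref{compare}).

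(ii) We have $\Hom_A(J,J)=A$, as $A$ is a maximal order. For $i\ge2$, the module $\Ext^i_A(J,J)\cong\Ext^{i+1}_A(A/J,J)$ has grade at least $3$, by (i). The alternating sum of the Hilbert series of the $\Ext^i_A(J,J)$ is $u_J(t^{-1})H_J(t)$. Therefore
\[
1\equiv u_J(t^{-1})u_J(t)\equiv1-2\Delta(J)(1-t)^2\pmod{(1-t)^3},
\]
and $\Delta(J)=0$. \qed

\begin{proposition}\label{selfext}
Let $P$ be a nonzero graded reflexive ideal of $A$. Then $\Ext^1_A(P,P)=0$, and $j(\Ext^i_A(P,P))\ge4$ for $i\ge2$. In particular, $\Delta(P)=0$.
\end{proposition}

\proof Dualising a presentation of $P^*$ gives an exact sequence
\begin{equation}\label{syzygy}
0\longrightarrow P\longrightarrow F^0\longrightarrow F^1\longrightarrow N\longrightarrow0
\end{equation}
with $F^0$ and $F^1$ graded free of finite rank. For $i\ge1$, the module $\Ext^i_A(P,P)\cong\Ext^{i+2}_A(N,P)$ has grade at least $i+2$, by Lemma \ref{grade}(i).

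Set $X=\Ext^1_A(P,P)$, so that $j(X)\ge3$. For the rest of the proof we work with right modules. As $P$ is also reflexive on the right, there is a right-hand version of (\ref{syzygy}). It shows that $\Hom_A(X,P)=\Ext^1_A(X,P)=0$.

Let $Y^\bullet$ be the complex that computes the self-extensions of the left module $P$ from a finite free resolution. Its terms are finite sums of shifts of the right module $P$, and $H^0(Y^\bullet)=A$. Writing $Z$ for the kernel of $Y^1\to Y^2$, we obtain an exact sequence
\[
0\longrightarrow Y^0/A\longrightarrow Z\longrightarrow X\longrightarrow0.
\]
Both $\Ext^1_A(X,Y^0)$ and $\Ext^2_A(X,A)$ vanish, so $\Ext^1_A(X,Y^0/A)=0$ and the sequence splits. Thus $X$ embeds in $Y^1$, which forces $X=0$. The last claim follows from Lemma \ref{grade}(ii). \qed

\section{Reduction modulo a normal element}\label{reduction}

The next lemma will be applied to a normal element of positive degree, to the parameter of a flat family, and to the homogenising element of a Rees ring.

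\begin{lemma}\label{lift}
Let $B$ be a ${\mathbb Z}$-graded noetherian domain, let $x$ be a nonzero homogeneous normal element in its graded Jacobson radical, and set $\overline B=B/xB$. Let $M$ be a finitely generated graded torsionfree $B$-module.

(i) The module $M^{**}/xM^{**}$ embeds in a free $\overline B$-module.

(ii) Suppose that $M/xM$ embeds in $\overline B(-e)$ with cokernel $T$ of grade at least $3$ over $\overline B$. Then the embedding lifts to an embedding $\varphi:M\to B(-e)$. If $M$ is reflexive, then $\varphi$ is an isomorphism.
\end{lemma}

\proof (i) This module embeds in $\Hom_B(M^*,\overline B)$, and $M^*$ is finitely generated.

(ii) Let $N$ be a finitely generated graded module on which $x$ acts injectively. Then $\Ext^i_B(N,\overline B)=\Ext^i_{\overline B}(N/xN,\overline B)$. If this vanishes, then right multiplication by $x$ is surjective on $\Ext^i_B(N,B)$. By Nakayama's Lemma,
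\begin{equation}\label{nak}
\Ext^i_{\overline B}(N/xN,\overline B)=0\quad\Longrightarrow\quad\Ext^i_B(N,B)=0.
\end{equation}
Now $\Ext^1_{\overline B}(M/xM,\overline B)\cong\Ext^2_{\overline B}(T,\overline B)=0$. Hence $\Ext^1_B(M,B)=0$, and the embedding lifts to a map $\varphi$ of degree zero. As $\varphi$ is injective modulo $x$, we have $\ker\varphi=x\ker\varphi$, so $\varphi$ is injective. For the same reason, $x$ acts injectively on the cokernel $C$ of $\varphi$, and $C/xC=T$. By (\ref{nak}), $\Hom_B(C,B)=\Ext^1_B(C,B)=0$. Thus $\varphi^*$ is an isomorphism, and the last claim follows. \qed

Consider the following condition on a connected graded noetherian domain $S$ of finite global dimension.
\begin{quote}
{\bf (G)}\quad If $F$ is a rank one $S$-module and $\Delta(F)\le0$, then $\Delta(F)=0$ and there is a nonzero map $F\to S(-e(F))$ of degree zero.
\end{quote}
The base field satisfies (G). If $S$ is regular and satisfies (G), then Lemma \ref{hull}(ii) shows that the map is an embedding of the kind required in Lemma \ref{lift}(ii).

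\begin{proposition}\label{normalext}
Let $S$ be a normal extension of a regular algebra that satisfies (G). Then $S$ satisfies (G).
\end{proposition}

\proof By Fact \ref{regular}, $S$ is regular. Let $x$ be the normal element, let $F$ be a rank one module with $\Delta(F)\le0$, and set $M=F^{**}$. Then $\Delta(M)\le\Delta(F)\le0$, by Lemma \ref{hull}(i). The $S/xS$-module $M/xM$ is torsionfree, by Lemma \ref{lift}(i), and $u_{M/xM}=u_M$. Condition (G) for $S/xS$ gives $\Delta(M)=0$, so $\Delta(F)=0$. Lemma \ref{lift}(ii) gives $M\cong S(-e(F))$. \qed

\begin{proposition}\label{generic}
Let $W$ be a discrete valuation ring with uniformiser $\pi$ and field of fractions $L$. Let $B$ be a flat family over $W$ such that $B/\pi B$ is regular and satisfies (G). Then $B_L$ satisfies (G).
\end{proposition}

\proof By Fact \ref{family}, $B_L$ is a noetherian domain of finite global dimension, and Lemma \ref{lift} applies to $B$ and $\pi$. Let $F$ be a rank one $B_L$-module with $\Delta(F)\le0$. Choose a finitely generated graded $B$-submodule $N$ of $F$ that spans $F$ over $L$. Inside $F^{**}=N^{**}\otimes_WL$, set
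\[
M=F\cap N^{**}.
\]
Then $M$ is finitely generated and $M\otimes_WL=F$. Moreover, $M/\pi M$ embeds in $N^{**}/\pi N^{**}$, so it is torsionfree over $B/\pi B$. Each $M_n$ is a free $W$-module of finite rank, and so $u_{M/\pi M}=u_F$. Condition (G) for $B/\pi B$ gives $\Delta(F)=0$, and Lemma \ref{lift}(ii) gives an embedding $M\to B(-e(F))$. Tensor this with $L$. \qed

\begin{theorem}\label{elementary}
Every elementary algebra is regular and satisfies (G).
\end{theorem}

\proof Regularity follows from Fact \ref{regular}. By induction and Proposition \ref{normalext}, it remains to consider $S=S'[x;\sigma,\delta]$, where $S'$ is regular and satisfies (G). Take $W=\k[\pi]_{(\pi)}$ and
\[
B=(S'\otimes_\k W)[x;\sigma,\pi\delta].
\]
The fibre $S'[x;\sigma]$ is a normal extension of $S'$. By the two propositions, $B_{\k(\pi)}\cong S\otimes_\k\k(\pi)$ satisfies (G). Extension of the base field preserves rank one modules and their invariants, and commutes with $\Hom_S(F,S)$. Hence $S$ satisfies (G). \qed

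\section{Deforming a reflexive ideal}\label{deform}

In this section, $V$ is a complete discrete valuation ring with uniformiser $h$, and $B$ is a flat family over $V$ whose fibre $A=B/hB$ is regular. We fix a nonzero graded reflexive ideal $P$ of $A$. The obstructions to deforming $P$ lie in $\Ext^2_A(P,P)$, which has grade at least $4$. So we first work modulo modules of that size.

A graded $B$-module is {\bf small} if each of its finitely generated graded submodules has a finite filtration whose factors are $A$-modules of grade at least $4$. Small modules are closed under submodules, factors, extensions and direct limits. Let $\cQ$ be the quotient of the category of graded $B$-modules by the small modules.

A bounded complex is small if its cohomology modules are small. Let $\cD(A)$ and $\cD(B)$ be the Verdier quotients, by the small complexes, of the bounded derived categories of graded $A$-modules and graded $B$-modules. Cohomology gives functors $H^i$ from these quotients to $\cQ$, and short exact sequences in $\cQ$ give triangles in $\cD(B)$.

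If two adjoint exact functors between the derived categories both preserve small complexes, then they induce adjoint functors between the quotients. This applies to $A\otimes^{\bf L}_B-$ and restriction of scalars. For $X\in\cD(B)$, define the graded $B$-module
\[
\Gamma^i(X)=\bigoplus_n\Hom_{\cD(B)}(B(-n),X[i]).
\]
If $X$ is a complex of $A$-modules, then $\Gamma^i(X)=\bigoplus_n\Hom_{\cD(A)}(A(-n),X[i])$, by adjunction.

\begin{lemma}\label{sections}
(i) If $M$ is a graded $B$-module, then $\Gamma^i(M)=0$ for $i<0$, and the kernel of $M\to\Gamma^0(M)$ is the largest small submodule of $M$.

(ii) $\Gamma^0(A)=A$ and $\Gamma^1(A)=\Gamma^2(A)=0$.

(iii) $\Gamma^0(P)=P$, and $\Gamma^1(P)$ is a finitely generated $A$-module of grade at least $4$.
\end{lemma}

\proof Let $E$ be $B(-n)$ or $A(-n)$. The morphisms $E\to Y$ in the quotient category form the direct limit of the groups $\Hom(X,Y)$ in the derived category, taken over the maps $X\to E$ with small cone. We may replace $X$ by $\tau_{\le0}X$. Thus we need only consider maps for which $X$ and the cone $C$ have no cohomology in positive degrees.

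(i) For such an $X$, we have $\Hom(X,M[i])=0$ when $i<0$. A map $B(-n)\to M$ with small image is zero in $\cD(B)$. The converse follows on applying $H^0$.

(ii) If $T$ is a finitely generated small $A$-module, then $\Ext^i_A(T,A)=0$ for $i\le3$. The same holds for any small $A$-module, since it has a continuous well-ordered filtration with cyclic small factors. So $\Hom(C,A[i])=0$ for $i\le3$. Hence $\Hom(A(-n),A[i])\to\Hom(X,A[i])$ is bijective for $i\le2$.

(iii) By (i), the functor $\Gamma^0$ is left exact. Applying it to (\ref{syzygy}) and using (ii), we get $\Gamma^0(P)=P$. Let $I$ be the image of $F^0$ in $F^1$. As $\Gamma^1(F^0)=0$, we have $\Gamma^1(P)\cong\Gamma^0(I)/I$. Also, $\Gamma^0(I)$ is the kernel of $F^1\to\Gamma^0(N)$. By (i), $\Gamma^1(P)$ is isomorphic to the largest small submodule of $N$. \qed

\begin{lemma}\label{unobstructed}
$\Hom_{\cD(A)}(P,P[2])=0$.
\end{lemma}

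\proof As $P$ is a bimodule, $P\otimes^{\bf L}_A-$ and $\RHom_A(P,-)$ are adjoint functors on the bounded derived category of graded $A$-modules. We check that they preserve small complexes.

Let $T$ be a finitely generated small $A$-module. The ideal $P$ has a finite free resolution on each side. So, as graded vector spaces, $\Tor^A_i(P,T)$ and $\Ext^i_A(P,T)$ are subfactors of finite sums of shifts of $T$. They are therefore small, by (\ref{compare}). Both functors commute with direct limits, so the same is true for every small $T$.

By Proposition \ref{selfext} and (\ref{compare}), the left modules $\Ext^i_A(P,P)$ are small for $i\ge1$. Hence the unit $A\to\RHom_A(P,P)$ is an isomorphism in $\cD(A)$, and
\[
\Hom_{\cD(A)}(P,P[2])\cong\Hom_{\cD(A)}(A,\RHom_A(P,P)[2])\cong\Hom_{\cD(A)}(A,A[2]).
\]
The last group is zero, by Lemma \ref{sections}(ii). \qed

\begin{lemma}\label{tower}
There are objects $M_1=P,M_2,M_3,\dots$ of $\cQ$, and exact sequences
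\[
0\to P\to M_{n+1}\xrightarrow{\ p_n\ }M_n\to0,\qquad
0\to M_n\xrightarrow{\ i_n\ }M_{n+1}\xrightarrow{\ p_1\cdots p_n\ }P\to0
\]
in $\cQ$, such that $i_np_n$ and $p_ni_n$ are both multiplication by $h$.
\end{lemma}

\proof We construct $M_n$ by induction, so that $\ann_{M_n}(h)\cong P$ in $\cQ$ and so that $p_1\cdots p_{n-1}$ induces an isomorphism $M_n/hM_n\cong P$.

Given $M_n$, set $X=A\otimes^{\bf L}_BM_n$. Its cohomology is $\ann_{M_n}(h)$ in degree $-1$ and $M_n/hM_n$ in degree $0$. Truncation gives a triangle
\[
P[1]\longrightarrow X\longrightarrow P\longrightarrow P[2]
\]
in $\cD(A)$, which splits by Lemma \ref{unobstructed}. So there is a morphism $\eta:X\to P[1]$ for which $H^{-1}(\eta)$ is an isomorphism. Complete its adjoint $M_n\to P[1]$ to a triangle
\[
P\longrightarrow M_{n+1}\longrightarrow M_n\longrightarrow P[1]
\]
in $\cD(B)$. The cohomology of $M_{n+1}$ is small outside degree zero. We may thus take $M_{n+1}$ to be a module, and $H^0$ gives the first sequence of the statement.

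Applying $A\otimes^{\bf L}_B-$ to this triangle, we obtain the exact sequence
\[
0\to P\to\ann_{M_{n+1}}(h)\to\ann_{M_n}(h)\xrightarrow{\ \partial\ }P\to M_{n+1}/hM_{n+1}\to M_n/hM_n\to0
\]
in $\cQ$. The counit $A\otimes^{\bf L}_BP\to P$ is an isomorphism on $H^0$, so $\partial=\pm H^{-1}(\eta)$, which is an isomorphism. This gives the induction hypothesis for $M_{n+1}$.

Multiplication by $h$ on $M_{n+1}$ has kernel $\ker p_n$ and image $\ker(p_1\cdots p_n)$. Hence it factors as $i_np_n$, with $i_n$ as in the second sequence. Finally, $p_ni_np_n=hp_n$ and $p_n$ is an epimorphism, so $p_ni_n=h$. \qed

\begin{theorem}\label{deformation}
There is a finitely generated graded torsionfree $B$-module $\cP$ such that $\cP/h\cP$ is isomorphic to a graded submodule $P'$ of $P$ with $j(P/P')\ge4$.
\end{theorem}

\proof Set $N^{(n)}=\Gamma^0(M_n)$, and let $P^{(n)}$ be its image in $\Gamma^0(P)=P$. The $P^{(n)}$ form a descending chain, and $h^nN^{(n)}=0$. Lemma \ref{tower} gives exact sequences of graded modules
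\begin{eqnarray}
&0\to P\to N^{(n+1)}\to N^{(n)}\to\Gamma^1(P),&\label{first}\\
&0\to N^{(n)}\to N^{(n+1)}\to P^{(n+1)}\to0.&\label{second}
\end{eqnarray}
In each degree $m$, all the terms have finite length over $V$. Comparing the two expressions for the difference between the lengths of $N^{(n+1)}_m$ and $N^{(n)}_m$, we find that
\[
\dim\,(P/P^{(n+1)})_m\le\dim\Gamma^1(P)_m.
\]
This bound does not depend on $n$. The chain $P^{(n)}$ stabilises in each degree, so the bound also holds for $P'=\bigcap_nP^{(n)}$. By Lemma \ref{sections}(iii) and (\ref{compare}), $j(P/P')\ge4$.

Define $\cP_m=\varprojlim_nN^{(n)}_m$ and $\cP=\bigoplus_m\cP_m$. The sequences (\ref{second}) form an inverse system, because $p_ni_n=h=i_{n-1}p_{n-1}$. Inverse limits are exact on modules of finite length, and $i_np_n=h$. So we obtain the exact sequence
\[
0\longrightarrow\cP\xrightarrow{\ h\ }\cP\longrightarrow P'\longrightarrow0.
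\]
Each $\cP_m$ is $h$-adically separated and $V$ is complete. Thus $\cP_m$ is free of finite rank over $V$. By Nakayama's Lemma, lifts of homogeneous generators of $P'$ generate $\cP$.

Finally, let $b\in B$ and $y\in\cP$ be nonzero and homogeneous. To show that $by\neq0$, we may assume that neither is divisible by $h$. Their images in $A$ and in $P'\subseteq A$ then have nonzero product. Hence $\cP$ is torsionfree. \qed

\section{Factoriality lifts from the associated graded ring}

Let $A$ be a ring with an exhaustive increasing filtration $(F_nA)_{n\in{\mathbb Z}}$. Its Rees ring is $\widetilde A=\bigoplus_n(F_nA)z^n\subseteq A[z^{\pm1}]$, and $\widetilde A/z\widetilde A=\gr A$. The filtration is {\bf Zariskian} if $\widetilde A$ is noetherian and $z$ lies in its graded Jacobson radical. This holds if $\gr A$ is noetherian and the filtration is either positive or complete; see \cite[Chapter II]{LvO}.

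\begin{theorem}\label{filtered}
Let $A$ be a ring with a Zariskian filtration. Suppose that $S=\gr A$ is either

(a) a regular algebra (possibly after its grading is reversed) whose graded reflexive ideals are principal, or

(b) a commutative regular unique factorisation domain.

\noindent Then $A$ is factorial.
\end{theorem}

\proof In both cases, the finitely generated graded $S$-modules of grade at least $3$ are closed under subfactors and extensions. Moreover, each nonzero graded ideal $J$ of $S$ has the following properties.

\smallskip
1) $\Hom_S(J,J)=S$.

2) $j(\Ext^3_S(N,J))\ge3$ for each finitely generated graded $S$-module $N$.

3) If $j(\Ext^1_S(J,J))\ge3$, then $J$ embeds in some $S(-e)$ with cokernel of grade at least $3$.
\smallskip

\noindent
In case (a), these follow from Fact \ref{orders} and Lemmas \ref{grade} and \ref{hull}(i), since $J^{**}$ is free. In case (b), only 3) needs comment. Write $J=fJ_0$, where $f$ is homogeneous and $J_0$ lies in no prime of height one. If $J_0$ lay in a prime ${\mathfrak p}$ of height two, then $J_{\mathfrak p}$ would have projective dimension one, and Nakayama's Lemma would give $\Ext^1_S(J,J)_{\mathfrak p}\neq0$. So $j(S/J_0)\ge3$, as required.

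The rings $\widetilde A$ and $A$ are noetherian domains, since $S$ is a domain and $\bigcap_nz^n\widetilde A=0$. Call a finitely generated graded right $\widetilde A$-module $X$ {\it negligible} if $X/Xz$ has grade at least $3$ over $S$. Factors of negligible modules are negligible. So are graded submodules. Indeed, if $Y\subseteq X$, then the Artin--Rees property shows that $Y/Yz$ is a subfactor of some $X/Xz^n$, and $X/Xz^n$ has a finite filtration by factors of shifts of $X/Xz$.

Let $I$ be a nonzero ideal of $A$ that is reflexive as a left module. Set $M=\widetilde A\cap I[z^{\pm1}]$. This is a graded ideal, and it is reflexive on the left by Fact \ref{local}. Also, $J=M/zM$ is the ideal $\gr I$ of $S$. Set $X^i=\Ext^i_{\widetilde A}(M,M)$. Multiplication by $z$ gives the long exact sequence
\begin{equation}\label{long}
\cdots\to X^i\xrightarrow{\ z\ }X^i\to\Ext^i_S(J,J)\to X^{i+1}\xrightarrow{\ z\ }X^{i+1}\to\cdots.
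\end{equation}
Since $\Ext^2_S(J,J)\cong\Ext^3_S(S/J,J)$, property 2) shows that $X^2$ is negligible.

We claim that $X^1$ is negligible too. By 1), each endomorphism of $J$ is right multiplication by an element of $S$. This lifts to $M$, because $M$ is two-sided. So $z$ acts injectively on $X^1$. As in (\ref{syzygy}), $M$ is a second syzygy of a finitely generated graded module $N$, and $X^1\cong\Ext^3_{\widetilde A}(N,M)$. Let $T$ be the submodule of $N$ consisting of the elements killed by powers of $z$. Choose $r$ with $z^rT=0$, and set $N'=N/T$. In the exact sequence
\[
\Ext^3_{\widetilde A}(N',M)\longrightarrow X^1\longrightarrow\Ext^3_{\widetilde A}(T,M),
\]
the last term is killed by $z^r$. The first term is negligible by 2), since its reduction modulo $z$ embeds in $\Ext^3_S(N'/zN',J)$. Thus $X^1z^r$ is negligible. As it is isomorphic to a shift of $X^1$, the claim follows.

By (\ref{long}), $\Ext^1_S(J,J)$ is an extension of a submodule of $X^2$ killed by $z$, by $X^1/X^1z$. It therefore has grade at least $3$. Property 3) and Lemma \ref{lift}(ii) now give $M=\widetilde Ay$, for some homogeneous $y$. Then $J=S\overline y$, and 1) shows that $\overline y^{-1}S\overline y=S$. So $J=\overline yS$, and $M=y\widetilde A$ by Nakayama's Lemma. Setting $z=1$, we see that $I=Aa=aA$ for some $a$. The hypotheses are left-right symmetric, so the proof is complete. \qed

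\section{Quantisations of affine space are factorial}

\begin{theorem}\label{main}
Let $\cA$ be a flat family over a Dedekind domain $R$. If one fibre of $\cA$ is elementary, then every regular fibre of $\cA$ is factorial. So is every ring with a Zariskian filtration whose associated graded ring is a regular fibre of $\cA$.
\end{theorem}

\proof Suppose that $S=\cA/{\mathfrak p}\cA$ is elementary and that $A=\cA/{\mathfrak q}\cA$ is regular. Filtered by degree, $A$ is its own associated graded ring. So, by Theorem \ref{filtered} and Fact \ref{orders}, it is enough to show that each nonzero graded reflexive ideal $P$ of $A$ is free as a left module. Set $e=e(P)$.

Let $V$ be the completion of $R_{\mathfrak q}$, with uniformiser $h$ and field of fractions $K$, and set $B=\cA_V$. Take $\cP$ and $P'$ as in Theorem \ref{deformation}. By Proposition \ref{selfext} and Lemma \ref{hull}(i),
\[
e(P')=e\qquad\mbox{and}\qquad\Delta(P')=0.
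\]

The graded $\cA_K$-module $\cP\otimes_VK$ is finitely presented. Hence it has the form $F\otimes_LK$, where $L$ is a subfield of $K$ that is finitely generated over the field of fractions of $R$, and $F$ is a finitely generated graded $\cA_L$-module. The module $F$ is torsionfree and has the same Hilbert series as $P'$.

The ${\mathfrak p}$-adic valuation extends to a discrete valuation of $L$: take the Gauss valuation on a maximal purely transcendental subextension, and then any extension of it to $L$. Let $W$ be the valuation ring. The fibre of $\cA_W$ is obtained from $S$ by extending the base field, so it is elementary. By Theorem \ref{elementary} and Proposition \ref{generic}, $\cA_L$ satisfies (G). As $u_F=u_{P'}$, there is a nonzero map $F\to\cA_L(-e)$ of degree zero.

Extend scalars to $K$. After multiplying by a suitable power of $h$, we may assume that this map sends $\cP$ into $B(-e)$ but not into $hB(-e)$. Reduction modulo $h$ gives a nonzero map $P'\to A(-e)$. By Lemma \ref{hull}(ii), this map is injective and its cokernel has grade at least $3$. The embeddings of $P'$ in $P$ and in $A(-e)$ therefore both induce isomorphisms of duals. Hence $P\cong(P')^{**}\cong A(-e)$. \qed

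\begin{corollary}\label{quantum}
The following algebras are factorial.

(i) Elementary algebras. These include the algebras ${\mathcal O}_q(M_{m,n})$ of quantum matrices, over any field and for any $q\neq0$.

(ii) The Sklyanin algebras $A(E,\sigma,{\mathcal L})$ of \cite{TV}, over an algebraically closed field, in every dimension and for every translation $\sigma$ of the elliptic curve $E$.

(iii) Graded Clifford algebras of finite global dimension, in characteristic different from $2$.

(iv) The quantised enveloping algebra $U_q(\g)$ of a complex semisimple Lie algebra, in the form of De Concini and Kac \cite{DK}, when $q\in{\mathbb C}^*$ has infinite order or odd order greater than $3$.
\end{corollary}

\proof (i) Use a constant family over $\k[s]$.

(ii) Tate and Van den Bergh \cite{TV} show that these algebras are regular, and that they form a flat family as $\sigma$ runs over $E$. The member at the identity is a polynomial ring. Restrict the family to an affine open subset of $E$ that contains both points.

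(iii) Such an algebra is generated by central elements $y_1,\dots,y_n$ of degree two and elements $x_1,\dots,x_n$ of degree one, subject to $x_ix_j+x_jx_i=M_{ij}$. Here $M$ is a symmetric matrix of linear forms in the $y_i$. The algebra is finite over its centre, so it is regular by Fact \ref{regular}. The Clifford algebra of $(1-s)M+s\,{\rm diag}(y_1,\dots,y_n)$ is free over $\k[s,y_1,\dots,y_n]$, and so is a flat family over $\k[s]$. Its fibre at $s=1$ is a skew polynomial ring.

(iv) Let $U'$ be the subalgebra generated by the $E_i$, the $K_i$ and the $F_i'=F_iK_i$. The $K_i$ are normal in $U'$, and
\[
E_iF_j'-q^{-(\alpha_i,\alpha_j)}F_j'E_i=\delta_{ij}(K_i^2-1)/(q_i-q_i^{-1}).
\]
Filter $U'$ by giving $E_i$ and $F_i'$ degree $2$, and $K_i$ degree $1$. By the triangular decomposition and the straightening relations for root vectors \cite{DK}, $\gr U'$ is a graded iterated Ore extension of ${\mathbb C}$. So $U'$ is factorial, by (i) and Theorem \ref{filtered}. As $U_q(\g)$ is obtained from $U'$ by inverting the $K_i$, the result follows from Fact \ref{local}. \qed

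\begin{corollary}
(i) Let $\g$ be a finite dimensional Lie algebra over any field. Then $U(\g)$ is factorial. If $\g=[\g,\g]$, then the centre of $U(\g)$ is a unique factorisation domain.

(ii) Let $G$ be a compact $p$-valued $p$-adic Lie group. Then the Iwasawa algebra ${\mathbb Z}_p[[G]]$ is factorial.
\end{corollary}

\proof Each of these rings has a positive or complete filtration whose associated graded ring is a commutative polynomial ring over a field. For ${\mathbb Z}_p[[G]]$, see \cite[Section 7]{CSS}. So Theorem \ref{filtered}(b) applies.

Let $a$ be a nonzero normal element of $U(\g)$, and let $v\in\g$. Then $[v,a]$ lies in $U(\g)a$ and has degree at most that of $a$. Thus $a$ spans a one dimensional $\g$-module. If $\g=[\g,\g]$, this module is trivial and $a$ is central. The nonzero central elements, taken up to units, then form the monoid of nonzero reflexive ideals. This is a free commutative monoid, by Facts \ref{orders} and \ref{fact-max}. \qed

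If a regular algebra satisfies (G), then it is factorial, by Proposition \ref{selfext}, Lemma \ref{hull}(ii) and Theorem \ref{filtered}. We do not know whether every regular algebra satisfies (G). By the proof of Theorem \ref{main}, it would be enough to place each regular algebra in a flat family with one fibre that is regular and satisfies (G) over every extension field.

\section{Appendix: some standard facts}

\begin{fact}\label{orders}\rm
A regular algebra is a domain and a maximal order \cite[Theorem 2.10]{St}. Let $A$ be any noetherian domain that is a maximal order, and let $I$ be a nonzero ideal. Then $I$ has endomorphism ring $A$ on each side. In particular, $I=Aa$ implies $I=aA$. The left and right double duals of $I$ are the same ideal of $A$. Under the product $(IJ)^{**}$, the nonzero reflexive ideals form the free commutative monoid on the nonzero reflexive primes. See \cite{MR} and \cite[Section 5.1]{McCR}.
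\end{fact}

\begin{fact}\label{fact-max}\rm
A factorial domain $A$ is a maximal order. Indeed, let $I$ be a nonzero ideal and let $c$ be a fraction with $Ic\subseteq I$. The double dual of the left module $I$ is a reflexive ideal, say $aA$, and $aAc\subseteq aA$. So $c\in A$, and the other side is similar. By Fact \ref{orders}, each nonzero normal nonunit is a product of generators of principal primes. If $A$ satisfies a polynomial identity, then each nonzero prime contains a nonzero central element, and hence a nonzero principal prime. This is the condition of \cite{CJ}.
\end{fact}

\begin{fact}\label{hilbert}\rm
A connected graded noetherian algebra of finite global dimension has finite Gelfand--Kirillov dimension. If $M$ is a nonzero finitely generated graded module over it, then $\GK M$ is the order of the pole of $H_M(t)$ at $t=1$. See \cite{SteZ}.
\end{fact}

\begin{fact}\label{regular}\rm
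A graded Ore extension of a regular algebra is regular \cite{LS}. So is a normal extension $S$ of a regular algebra $S/xS$. It is noetherian by \cite[Lemma 8.2]{ATV}, and it satisfies the Auslander and Cohen--Macaulay conditions by \cite[Theorem 5.10]{Le}. Its global dimension is finite because ${\rm pd}_S\,\k\le{\rm pd}_{S/xS}\,\k+1$. A connected graded noetherian algebra of finite global dimension that satisfies a polynomial identity is regular \cite{StaZ}.
\end{fact}

\begin{fact}\label{family}\rm
Let $B$ be a flat family over a discrete valuation ring $W$ with uniformiser $\pi$ and field of fractions $L$, and suppose that $B/\pi B$ is regular. Then $\pi$ lies in the graded Jacobson radical of $B$. The $\pi$-adic associated graded ring of $B$ is a polynomial ring over $B/\pi B$, and the submodules of each $B_n$ are closed. So $B$ and $B_L$ are noetherian domains. The minimal graded free resolution of $W$ over $B$ reduces to that of $W/\pi W$ over $B/\pi B$, and hence is finite. So $B_L$ has finite global dimension.
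\end{fact}

\begin{fact}\label{local}\rm
Let $A'$ be the localisation of a noetherian domain $A$ at a set of nonzero normal elements, and let $I$ be a reflexive left ideal of $A'$. Duals commute with localisation, so the left ideal $(I\cap A)^{**}$ of $A$ is contained in $I$. Thus $I\cap A$ is reflexive, and similarly on the right. In particular, $A'$ is factorial whenever $A$ is.
\end{fact}

\end{document}
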